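# De Giorgi's conjecture for gradient systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Savin's theorem for the vector Allen–Cahn system. For a double-well potential with a unique nondegenerate heteroclinic, bounded entire minimizers are one-dimensional in dimensions N ≤ 7. We deduce the Fazly–Ghoussoub conjecture for orientable double-well systems in the optimal range N ≤ 8, under Savin's limit hypothesis. We also settle the De Giorgi problem of Berestycki, Lin, Wei and Zhao for Δu = uv², Δv = u²v. Monotone solutions are one-dimensional in the plane, with no growth assumption, and there are counterexamples in every dimension N ≥ 3.

## 1. Introduction

Consider
$$\Delta u=\nabla W(u),\qquad u:\mathbb R^N\to\mathbb R^m,\quad W\in C^2(\mathbb R^m),\quad N\ge2. \tag{1.1}$$
The system is *orientable* if, after changing the signs of some components, $W_{ij}<0$ for $i\ne j$. A solution is *monotone* ("H-monotone" in [FG, GP]) if, with these signs, $\partial_Nu_i>0$ for all $i$. The paper of Ghoussoub and Pass [GP] is motivated by three questions.

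1. Are bounded monotone solutions one-dimensional for $N\le8$? This is the Fazly–Ghoussoub conjecture [FG].
2. In which dimensions are all monotone solutions of
$$\Delta u=uv^2,\qquad \Delta v=u^2v,\qquad u,v>0 \tag{1.2}$$
one-dimensional? Here monotone means $\partial_Nu>0>\partial_Nv$. This question comes from [BLWZ] and is part of Open Problem 1 in [BTWW].
3. Do the components of a monotone solution have common level sets? This is Conjecture 3.1 of [GP].

### Previous results

For the scalar Allen–Cahn equation, Savin [Sa] proved that minimizers are one-dimensional for $N\le7$. He proved the same for $N\le8$ for monotone solutions tending to $\pm1$ as $x_N\to\pm\infty$. Both ranges are sharp [LWW, dPKW]. Recent preprints remove the limit hypothesis in the scalar case, for $N=4$ [C+, L+] and for $N\le8$ [OA]. Savin's proof uses the maximum principle, and Wang's proof [W1] uses Modica's inequality. Both tools fail for general systems.

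For systems, Question 1 has a positive answer for $N\le3$ [FG]. Minimizers have been classified in the plane under various hypotheses [Fu, Ge], and in higher dimensions under symmetry assumptions [AF2]. For particular condensate models there are symmetry theorems under uniform limits [FSS], a De Giorgi theorem in $\mathbb R^3$, and curvature estimates [WZ]. To my knowledge, Savin's theorem was not known for general vector potentials.

Solutions of (1.2) are known to be one-dimensional in three cases:

- they grow linearly [W2, W3];
- they grow polynomially and have uniform limits as $x_N\to\pm\infty$ [FS];
- they grow polynomially, are monotone, and $N=2$ [Fa].

The three-dimensional theorem of [FG] does not apply to (1.2), which has no bounded solutions [NTTV].

### New results

Write $e(v)=\frac12|\nabla v|^2+W(v)$ and $E(v,\Omega)=\int_\Omega e(v)$. A *minimizer* minimizes $E$ under compactly supported perturbations. A *blow-down* of $u$ is an $L^1_{loc}$ limit of $u(r_k\cdot)$ with $r_k\to\infty$. We assume:

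**(H1)** $W\ge0$ and $\liminf_{|p|\to\infty}W(p)>0$. The set of wells $A=\{W=0\}$ is finite, and $\nabla W=0$, $D^2W>0$ on $A$.

Let $d$ be the geodesic distance for the length element $\sqrt{2W}\,|dp|$. Fix distinct wells $a_\pm$ and put $\sigma=d(a_-,a_+)$. A *connection* is a curve $v\in H^1_{loc}(\mathbb R)$ with $v(\pm\infty)=a_\pm$. By the usual reparametrization, $\sigma$ is the infimum of $J(v)=\int_{\mathbb R}e(v)$ over connections.

**(H2)** $\sigma<d(a_-,a)+d(a,a_+)$ for every other well $a$.

**(H3)** The minimizing connection $U$ is unique up to translation, and the $L^2$ kernel of $L=-\partial_t^2+D^2W(U)$ is $\mathbb RU'$.

**Theorem 1.** *Assume (H1)–(H3), and let $u$ be a nonconstant bounded minimizer on $\mathbb R^N$. Then $u(x)=U(x\cdot\nu-s)$, for some unit vector $\nu$ and $s\in\mathbb R$, in each of the following cases.*

*(a) $N$ is arbitrary, and some blow-down equals $a_+$ and $a_-$ on the two sides of a hyperplane.*

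*(b) $A=\{a_-,a_+\}$ and $N\le7$.*

*(c) $A=\{a_-,a_+\}$, $N=8$, and $\xi\cdot u$ is nondecreasing in $x_8$ for some $\xi$ with $\xi\cdot(a_+-a_-)>0$.*

No orientability or symmetry is assumed. Uniqueness of $U$ cannot be dropped, even for $N=2$ [Sch, Fu]. For orientable systems, (H3) turns out to be automatic.

**Theorem 2.** *Let $a_-<a_+$ componentwise, and let $K$ be the box $[a_-,a_+]$. Suppose that $W=0$, $\nabla W=0$ and $D^2W>0$ at $a_\pm$, that $W>0$ elsewhere in $K$, and that $W_{ij}<0$ in the interior of $K$ for $i\ne j$.*

*Let $N\le8$, and let $u$ solve (1.1) with $\partial_Nu_i>0$ for all $i$ and $u(x',x_N)\to a_\pm$ pointwise as $x_N\to\pm\infty$. Then $u=U(x\cdot\nu-s)$. In particular, the level sets of all components are the same parallel hyperplanes.*

This applies to the potential $\sum_{i\ne j}|u_i-u_j|^2+\frac14\sum_i(1-u_i^2)^2$ of [GP, §5.1]. Taking all components equal to the solution of [dPKW] shows that $N\le8$ is sharp. After a sign change, it also applies to condensate domain walls, where $W=\frac14(1-u^2-v^2)^2+\kappa u^2v^2$ with $\kappa>0$.

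**Theorem 3.** *(a) Every monotone solution of (1.2) in $\mathbb R^2$ is one-dimensional.*

*(b) For every $N\ge3$, system (1.2) has a monotone, energy-minimizing solution such that*
$$r^{-2}(u,v)(r\,\cdot)\to(P^+,P^-)\quad\text{locally uniformly as } r\to\infty,\qquad P=x_1^2-x_2^2 .$$
*It tends pointwise to $(\infty,0)$ as $x_N\to+\infty$ and to $(0,\infty)$ as $x_N\to-\infty$. Neither component is one-dimensional, and the components do not have common level sets.*

Theorem 3 answers Question 2 completely and disproves the conjecture in Question 3 as stated. Minimizers are stable, so it also answers the stable version of Question 2 negatively for $N\ge3$. We do not settle that version for $N=2$, nor Question 1 beyond the hypotheses of Theorem 2.

The proof of Theorem 1 follows De Giorgi's excess-decay scheme. The idea of building competitors from stability on slices appears in the work of De Philippis, Halavati and Pigati on the abelian Higgs model [DHP]. The key point here is a gluing whose cost is negligible compared with the excess, however small the excess is.

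## 2. Preliminaries for Theorem 1

To cover Theorem 2, we allow a constraint. Let $K\subset\mathbb R^m$ be closed and convex. All maps, paths and competitors take values in $K$, and (H1) is required only on $K$. We assume in addition that $u$ and $U$ solve their Euler–Lagrange equations and that $L\ge0$. These assumptions are automatic when $K=\mathbb R^m$.

Put $n=N-1$. Fix a compact convex set $K_0\subset K$ containing $A$ and the ranges of $u$ and $U$. On $K_0$ we have $W\asymp\operatorname{dist}(\cdot,A)^2$. The map $u$ is bounded in $C^{1,1/2}$, and $U-a_\pm$, $U'$, $U''$ decay exponentially at $\pm\infty$.

If $\psi$ is 1-Lipschitz for $d$, then for every unit vector $\nu$,
$$|\partial_\nu\psi(v)|\le\sqrt{2W(v)}\,|\partial_\nu v|\le\tfrac12|\partial_\nu v|^2+W(v)\quad\text{a.e.} \tag{2.1}$$
Choose such a function $\phi$ with $\phi(a_-)=0$, $\phi(a_+)=\sigma$, and
$$\phi(b)-\phi(a)<d(a,b)\quad\text{for all pairs of distinct wells }(a,b)\ne(a_-,a_+). \tag{2.2}$$
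To construct it, start with $\frac12(\sigma+d(a_-,\cdot)-d(a_+,\cdot))$ on $A$. By (H2), this satisfies (2.2) for pairs involving $a_-$ or $a_+$. Multiply its values at the other wells by a factor slightly below 1, and take a 1-Lipschitz extension.

Call a curve *calibrated* if $e(v)=\phi(v)'$ a.e. A calibrated curve with $0<J(v)<\infty$ is a minimizing connection. Indeed, it has limits $b_\pm\in A$, and $d(b_-,b_+)\le J(v)=\phi(b_+)-\phi(b_-)$. Hence $b_\pm=a_\pm$ by (2.2).

The next three lemmas are variants of known results; see [Sch], [CC, AF1] and [Mo, Ba] respectively.

**Lemma 2.1.** *Under (H1) and (H2), a minimizing connection exists. If (H3) also holds, there is $\delta_0>0$ such that every connection with $J(v)\le\sigma+\delta_0$ satisfies*
$$\min_s\|v-U(\cdot-s)\|_{H^1}^2\le C\,(J(v)-\sigma).$$

*Proof.* Let $v_k$ be connections with $J(v_k)\to\sigma$. They are uniformly bounded by (H1). Translate them so that $\phi(v_k(0))$ is a fixed number in $(0,\sigma)\setminus\phi(A)$. A subsequence converges to some $v$, locally uniformly and weakly in $H^1_{loc}$. The nonnegative functions $e(v_k)-\phi(v_k)'$ have integrals tending to zero, so $v$ is calibrated. Since $v(0)\notin A$, it is a minimizing connection.

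Both terms of $J$ are lower semicontinuous and their sum converges. Thus $v_k'\to v'$ in $L^2$ and $W(v_k)\to W(v)$ in $L^1$. The tails of $v_k$ therefore have uniformly small energy. They stay near $a_\pm$, where $|p-a_\pm|^2\le CW(p)$. Hence $v_k-v\to0$ in $H^1$.

Under (H3), translate again to minimize the $L^2$ distance to $U$. Then $\xi_k=v_k-U$ is orthogonal to $U'$ and tends to zero in $H^1$. The essential spectrum of $L$ is bounded away from zero, so
$$J(v_k)-\sigma=\tfrac12\langle L\xi_k,\xi_k\rangle+o(\|\xi_k\|_{L^2}^2)\ge c\|\xi_k\|_{H^1}^2 .$$
The estimate follows by contradiction. ∎

**Lemma 2.2.** *For $a\in A$ and $x\in\mathbb R^N$, put $V(r)=\int_{B_r(x)}|u-a|^2+|\nabla u|^2$. There is $\eta_0>0$ such that the following hold for $r\ge1$.*

*(i) $E(u,B_r(x))\le Cr^n$.*

*(ii) If $|u(x)-a|\ge\eta>0$, then $V(r)\ge c_\eta r^N$.*

*(iii) If $|u-a|\le\eta_0$ on $B_r(x)$, then $|u(x)-a|+|\nabla u(x)|\le Ce^{-cr}$.*

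*Proof.* Compare $u$ with the map that equals $a$ on $B_r(x)$ and interpolates to $u$ across a unit shell. This gives
$$E_r:=E(u,B_r(x))\le C\,(V(r+1)-V(r)), \tag{2.3}$$
and (i) follows.

Choose $\eta_0$ so that the wells are at least $6\eta_0$ apart. In case (iii), $V(j)\le CE_j$ for $j\le r$. Iterating (2.3) gives $V(1)\le Ce^{-cr}$, and interpolation with the $C^{1,1/2}$ bound proves (iii).

For (ii), let $\chi:\mathbb R^m\to[0,1]$ be Lipschitz, equal to 0 on $B_{\eta_0}(a)$ and to 1 outside $B_{2\eta_0}(a)$. Then
$$|\nabla\chi(u)|\le Ce(u),\qquad |u-a|^2\le C\big(W(u)+\chi(u)^{N/n}\big).$$
If $V(j)\le c_0j^N$ with $c_0$ small, then $\chi(u)$ vanishes on half of $B_j(x)$. The Sobolev–Poincaré inequality then gives $V(j)\le C(E_j+E_j^{N/n})$. Since $V(1)$ is bounded below in terms of $\eta$, (2.3) shows that for each integer $j\ge1$,
$$V(j)>c_0j^N\quad\text{or}\quad V(j+1)\ge V(j)+c'_\eta V(j)^{n/N}.$$
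Induction gives $V(j)\ge c_\eta j^N$ for small $c_\eta$. ∎

**Lemma 2.3.** *Let $r_k\to\infty$ and $u_k=u(r_k\cdot)$, possibly composed with rotations. Put $E_k(v,\Omega)=\int_\Omega\frac1{2r_k}|\nabla v|^2+r_kW(v)$.*

*(i) A subsequence converges in $L^1_{loc}$ to some $u_\infty\in BV_{loc}(\mathbb R^N;A)$. The convergence is locally uniform on any open set where $u_\infty$ is constant. The map $u_\infty$ is not constant in any neighbourhood of $0$.*

*(ii) Let $v_k$ be $K_0$-valued, with $E_k(v_k,B_{s'})$ bounded and $u_k-v_k\to0$ in $L^2(B_{s'}\setminus B_s)$, where $s<s'$. Then*
$$\limsup E_k(u_k,B_s)\le\limsup E_k(v_k,B_{s'}).$$

*Proof.* By Lemma 2.2(i), $W(u_k)\to0$ in $L^1_{loc}$, and the functions $\chi(u_k)$ above are bounded in $BV_{loc}$. This gives compactness. Lemma 2.2(ii) gives the other claims in (i), since $u$ is nonconstant.

For (ii), interpolating between $v_k$ and $u_k$ across a shell $S$ of width $1/r_k$ costs at most
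$$C\Big(E_k(u_k,S)+E_k(v_k,S)+r_k\int_S|u_k-v_k|^2\Big).$$
The annulus contains at least $cr_k$ disjoint such shells, so on one of them the cost tends to zero. Now use minimality. ∎

## 3. Proof of Theorem 1

Define the excess
$$\mathcal E(r)=r^{-n}\min_{|\nu|=1}\int_{B_r}\big[e(u)-\partial_\nu\phi(u)\big].$$
By (2.1), the integrand is at least $\frac12(|\nabla u|^2-|\partial_\nu u|^2)\ge0$. If $\mathcal E\equiv0$, compactness gives a single $\nu$ for which the integrand vanishes a.e. Then $u$ is a calibrated function of $x\cdot\nu$, which is the desired conclusion. We therefore assume, for a contradiction, that
$$r^n\mathcal E(r)\ge c_*>0\qquad\text{for }r\ge r_*. \tag{3.1}$$

**Proposition 3.1.** *Under (3.1), there are $\theta\in(0,1)$, $\epsilon_0>0$ and $r_0$ such that $r\ge r_0$ and $\mathcal E(r)\le\epsilon_0$ imply $\mathcal E(\theta r)\le\frac12\mathcal E(r)$.*

*Proof.* Take any sequence $r\to\infty$ with $\epsilon^2:=\mathcal E(4r)\to0$; we omit its index. It suffices to prove that, along a subsequence,
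$$\limsup\epsilon^{-2}\mathcal E(4\theta r)\le C_N\theta^2\qquad\text{for }0<\theta<1/16. \tag{3.2}$$
Rotate so that the optimal direction is the last coordinate direction. Write $x=(y,t)$, and let $D_s$ be the ball of radius $s$ in $\mathbb R^n$. By (3.1), errors of size $e^{-cr}$ are $o(\epsilon^2r^n)$.

**Step 1: the interface has height $o(r)$.** Let $u_\infty$ be the blow-down. In $B_4$, the rescaled energy measures converge to $\partial_t\phi(u_\infty)$. By (2.1),
$$|D\psi(u_\infty)|\le\partial_t\phi(u_\infty)\quad\text{in }B_4$$
for every $\psi$ that is 1-Lipschitz for $d$. Taking $\psi=\phi$ shows that $\phi(u_\infty)$ is a nondecreasing function of $t$ alone.

If $a$ is a third well, (2.2) allows us to take $\psi=\phi\pm c1_{\{a\}}$ on $A$, with $c$ small. The inequality then shows that the $t$-derivative of $1_{\{u_\infty=a\}}$ vanishes, and next that its $y$-derivatives vanish. By Lemma 2.3(i), it follows that $u_\infty=a_\pm$ on $B_4\cap\{\pm t>0\}$.

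Lemmas 2.3(i) and 2.2(iii) now give $1\le h=o(r)$ such that
$$|u-a_\pm|+|\nabla u|\le Ce^{-c(|t|-h)}\qquad\text{for }y\in D_r,\ \ h\le\pm t\le2r. \tag{3.3}$$
Define $\hat u$ on $D_r\times\mathbb R$ to be $u$ for $|t|\le r$ and $a_\pm$ for $\pm t\ge r+1$, with a linear cutoff between.

**Step 2: a height function.** Put
$$g(y)=\int_{\mathbb R}e(\hat u)\,dt-\sigma,\qquad F(y)=\frac1\sigma\int_{\mathbb R}\big[\phi(U(t))-\phi(\hat u(y,t))\big]dt .$$
Then $|F|\le Ch$ and $\int_{D_r}g\le(4^n+o(1))\epsilon^2r^n$. Moreover, $g$ is a sum of two nonnegative terms:
$$g=\tfrac12\|\nabla_y\hat u(y,\cdot)\|_{L^2}^2+\big(J(\hat u(y,\cdot))-\sigma\big). \tag{3.4}$$
For $\nu=(-p,1)/\sqrt{1+|p|^2}$ we have the identity
$$0\le\int_{\mathbb R}\big[e(\hat u)-\partial_\nu\phi(\hat u)\big]dt=g+\sigma-\sigma\frac{1+p\cdot\nabla F}{\sqrt{1+|p|^2}} . \tag{3.5}$$
Optimizing in $p$ gives $\min(|\nabla F|,|\nabla F|^2)\le Cg$.

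We apply the standard Lipschitz truncation. Let $Z_1\subset D_r$ be the set where the maximal function of $|\nabla F|1_{D_r}$ exceeds 2. Then
$$|Z_1|\le C\int_{\{|\nabla F|>1\}}|\nabla F|\le C\int_{D_r}g,$$
and there is a $C$-Lipschitz function $f$, with $|f|\le Ch$, that equals $F$ off $Z_1$. Set $Z=Z_1\cup\{g>\delta_0\}$ and $G=g+1_Z$. Then
$$\int_{D_r}G\le C\epsilon^2r^n,\qquad |\nabla f|^2+|\nabla F-\nabla f|\le CG. \tag{3.6}$$

Let $\rho(y,t)=\hat u(y,t)-U(t-f(y))$. We claim that, for a.e. $y$,
$$\|\nabla_y\rho(y,\cdot)\|_{L^2}^2\le CG(y),\qquad\|\rho(y,\cdot)\|_{H^1}^2\le Ch\,G(y). \tag{3.7}$$
The first bound follows from (3.4) and (3.6). On $Z$ the second follows from (3.3), since $G\ge1$ there.

Off $Z$, Lemma 2.1 gives $s$ with $\|\hat u(y,\cdot)-U(\cdot-s)\|_{H^1}\le C\sqrt g$. The formula defining $F$ assigns the value $s$ to $U(\cdot-s)$. Also, on $K_0$,
$$|\phi(p)-\phi(p')|\le C\big(\operatorname{dist}(p,A)+|p-p'|\big)|p-p'|.$$
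Cauchy–Schwarz gives $|f(y)-s|=|F(y)-s|\le C\sqrt g$, which proves (3.7).

**Step 3: the lower bound.** Let $\bar f$ be the mean of $f$. By (3.6), after passing to a subsequence:

- $(f(r\cdot)-\bar f)/(\epsilon r)\to f_\infty$ weakly in $H^1(D_1)$ and strongly in $L^2$;
- $\epsilon^{-1}(\nabla F)(r\cdot)\to\nabla f_\infty$ weakly in $L^1$;
- $\epsilon^{-2}g(r\cdot)\to\mu$ and $\epsilon^{-2}G(r\cdot)\to\lambda$ as measures on $D_1$.

Use (3.5) with slope $\epsilon p$, rescale, and divide by $\epsilon^2$. The result converges to the nonnegative measure
$$\mu+\sigma\big(\tfrac12|p|^2-p\cdot\nabla f_\infty\big)dz. \tag{3.8}$$
Letting $p$ range over a countable dense set gives $\mu\ge\frac\sigma2|\nabla f_\infty|^2dz$.

**Step 4: the upper bound.** Fix $s\in(\frac12,1)$ with $\lambda(\partial D_s)=0$. Fix also a small $\tau>0$ and $\psi\in C^\infty(\overline{D_1})$. Let $\xi$ be a cutoff equal to 1 on $D_{sr}$ and to 0 outside $D_{(s+\tau)r}$, with $|\nabla\xi|\le2/(\tau r)$. Put
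$$\tilde f=\xi\,\big(\bar f+\epsilon r\psi(\cdot/r)\big)+(1-\xi)f.$$
By averaging, there is a unit shell $S=D_{R+1}\setminus D_R$ inside $D_{(s+2\tau)r}\setminus D_{(s+\tau)r}$ with
$$\int_SG\le\frac{C}{\tau r}\,\epsilon^2r^n. \tag{3.9}$$
On $D_{R+1}\times\mathbb R$, define
$$v(y,t)=U(t-\tilde f(y))+(|y|-R)^+\rho(y,t).$$
Over $S$ this is a convex combination of $U(t-f)$ and $\hat u$. Thus $v$ takes values in $K_0$ and equals $\hat u$ on the lateral boundary.

Over $D_R$ we have exactly $\int e(v)\,dt-\sigma=\frac\sigma2|\nabla\tilde f|^2$, because $\int|U'|^2=\sigma$. Since $U$ is a critical point, $J(U+\zeta)\le\sigma+C\|\zeta\|_{H^1}^2$ whenever $U+\zeta$ takes values in $K_0$. So (3.6) and (3.7) give $\int e(v)\,dt-\sigma\le ChG$ over $S$.

We have $\tilde f=o(r)$, with bounded gradient. Hence $v$ can be joined to $u$ in $r-1\le|t|\le r$ at exponentially small cost. Minimality yields
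$$\int_{D_{sr}}g\le\frac\sigma2\int_{D_R}|\nabla\tilde f|^2+Ch\int_SG+Ce^{-cr}.$$
By (3.9) and $h=o(r)$, the last two terms are $o(\epsilon^2r^n)$. With $T=\{s\le|z|\le s+2\tau\}$, we obtain in the limit
$$\mu(D_s)\le\frac\sigma2\int_{D_s}|\nabla\psi|^2+C\lambda(T)+C\int_T\big(|\nabla\psi|^2+\tau^{-2}|\psi-f_\infty|^2\big).$$
By density, this holds for every $\psi\in H^1(D_1)$. Take $\psi$ harmonic in $D_s$ and equal to $f_\infty$ outside, and let $\tau\to0$. Together with Step 3, this shows that $f_\infty$ is harmonic in $D_s$ and that $\mu=\frac\sigma2|\nabla f_\infty|^2dz$ there.

**Step 5: tilting.** Take $p=\nabla f_\infty(0)$ in (3.8). Since $B_{4\theta r}\subset D_{4\theta r}\times(-r,r)$,
$$\limsup\epsilon^{-2}\mathcal E(4\theta r)\le(4\theta)^{-n}\frac\sigma2\int_{D_{4\theta}}|\nabla f_\infty-\nabla f_\infty(0)|^2\le C_N\theta^2.$$
The last inequality uses interior estimates for harmonic functions and $\mu(D_1)\le4^n$. This proves (3.2). ∎

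*Proof of Theorem 1(a).* Let $r_k$ give the flat blow-down, with normal $\nu$ pointing into the phase $a_+$. The hyperplane contains $0$ by Lemma 2.3(i). Apply Lemma 2.3(ii) with $v_k=U(r_kx\cdot\nu)$, $s=1$ and $s'\downarrow1$. This gives $\limsup E_k(u_k,B_1)\le\sigma|D_1|$. By the divergence theorem, $\int_{B_1}\partial_\nu\phi(u_k)\to\sigma|D_1|$. Hence $\mathcal E(r_k)\to0$.

We may assume $\theta r_0\ge r_*$. Iterating Proposition 3.1 downward from $r_k$ gives radii $r_k'\in[\theta r_0,r_0)$ with $\mathcal E(r_k')\to0$. This contradicts (3.1). ∎

*Proof of Theorem 1(b) and (c).* For a blow-down, let $\Omega=\{u_\infty=a_+\}$. By (2.1), $\sigma\operatorname{Per}(\Omega,B)\le\liminf E_k(u_k,B)$ for every ball $B$. Any compact perturbation of $\Omega$ has Modica's recovery sequence [Mo]: approximate it by smooth sets, and compose $U(r_k\cdot)$ with the signed distance. Lemma 2.3(ii) then shows that $\Omega$ minimizes perimeter.

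By a diagonal argument, a tangent cone to $\Omega$ at infinity is also a blow-down of $u$. We may therefore assume that $\Omega$ is a minimizing cone. It is nontrivial by Lemma 2.3(i). For $N\le7$, such a cone is a half-space by Simons' theorem [Gi].

For $N=8$, the cone is smooth away from the origin [Gi]. Its link $\Gamma$ is a compact minimal hypersurface of the sphere, connected by Frankel's theorem. In case (c), the last component $\omega$ of the inner normal is nonnegative and solves $\Delta_\Gamma\omega+|\mathrm{II}|^2\omega=0$. If $\omega\equiv0$, the cone is invariant in $x_8$, hence smooth at its vertex and flat. Otherwise $\omega>0$, and integration gives $\mathrm{II}=0$. In every case (a) applies. ∎

## 4. Proof of Theorem 2

We verify the hypotheses of Sections 2 and 3, with the box $K$ as the constraint. Conditions (H1) and (H2) hold by assumption.

**Constrained minimizers solve the equation.** By orientability, $W_i\ge W_i(a_+)=0$ on the upper $i$-th face of $K$, and $W_i\le0$ on the lower one. If $\pi$ is the projection onto $K$, Taylor's formula gives $W(\pi p)\le W(p)+C|p-\pi p|^2$ near $K$. For a constrained minimizer $v$ and a test map $\xi$,
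$$E(v)\le E(\pi(v+s\xi))\le E(v+s\xi)+Cs^2.$$
So the first variation vanishes.

**Strong comparison.** If $v\le w$ are $K$-valued solutions, then $\Delta(w_i-v_i)\le C(w_i-v_i)$. On a connected open set, either $w_i>v_i$ or $w_i\equiv v_i$. In particular, minimizing connections take values in the interior of $K$.

**Condition (H3).** Minimizing connections exist by Lemma 2.1. Suppose two of them satisfy $U_i(0)=\tilde U_i(0)$ for some $i$. Let $w$ and $v$ be their componentwise maximum and minimum. Orientability implies submodularity, as noted in [GP], so $J(w)+J(v)\le2\sigma$. Both are therefore minimizing, and strong comparison gives $w_i\equiv v_i$. Then $W_i(w)=W_i(v)$, and strict orientability forces $w=v$.

It follows that $U$ is unique up to translation. Comparing $U$ with its translates shows that each $U_i$ is injective, hence increasing. Since $LU'=0$, the strong maximum principle gives $U_i'>0$. For compactly supported $\xi_i=U_i'\zeta_i$, integration by parts gives
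$$\langle L\xi,\xi\rangle=\int\sum_i(U_i')^2(\zeta_i')^2+\sum_{i<j}|W_{ij}(U)|\,U_i'U_j'(\zeta_i-\zeta_j)^2 .$$
By Fatou's lemma, the inequality "$\ge$" holds for all $\xi\in H^1$. Thus $L\ge0$ and $\ker L=\mathbb RU'$.

**Minimality of $u$** (compare [AAC]). Let $v$ be a constrained minimizer in a ball $B$ with boundary values $u$. By strong comparison, $v(\overline B)$ lies in the interior of $K$. The limit hypothesis gives $u(x',x_N+s)>v$ on $\overline B$ for large $s$. Decrease $s$. A first contact at some $s>0$ would be interior, contradicting strong comparison. Hence $u\ge v$, and symmetrically $u\le v$.

Theorem 1(b) or (c), in its constrained form, now applies. ∎

## 5. Proof of Theorem 3(a)

From now on, consider positive solutions of
$$\Delta u=\beta uv^2,\qquad\Delta v=\beta u^2v,$$
with energy $\int|\nabla u|^2+|\nabla v|^2+\beta u^2v^2$. The rescaled pair $\Lambda^{-1}(u,v)(x_0+r\cdot)$ solves the same system with coupling $\beta\Lambda^2r^2$. We use two known facts, in dimensions 2 and 3, about locally uniformly bounded families of solutions.

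**(F1)** The family is locally uniformly Lipschitz, independently of $\beta$ [SZ].

**(F2)** If $\beta\to\infty$, a subsequence converges locally uniformly to $(h^+,h^-)$ with $h$ harmonic [NTTV, TT, DWZ]; see also the appendix of [FS].

By Farina's theorem [Fa], it suffices to show that a monotone solution of (1.2) in $\mathbb R^2$ grows polynomially. Suppose that $s=u+v$ does not. We select points in the spirit of Wiman–Valiron theory.

For each integer $p\ge1$, put $k(r)=1/r-1/R$, with $R$ so large that
$$\max_{1\le|x|\le R}s(x)k(|x|)^p>p^2+\max_{\overline{B_2}}s.$$
Let $x_p$ be a maximum point and $r_p=|x_p|$. Then $2<r_p<R$. Set
$$\rho_p=r_p^2k(r_p)/p\le\min(r_p,R-r_p)/p.$$
Since $k\le1$, we have $s(x_p)\rho_p\ge p$.

Along a subsequence, $x_p/r_p\to\omega$. Locally uniformly in $x$,
$$\frac{k(|x_p+\rho_px|)}{k(r_p)}=1-\frac{\omega\cdot x+o(1)}p,\qquad\text{so}\qquad\frac{s(x_p+\rho_px)}{s(x_p)}\le e^{\omega\cdot x}+o(1).$$
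By (F2), the rescaled solutions give an entire harmonic function $h$ with
$$|h(0)|=1,\qquad|h|\le e^{\omega\cdot x},\qquad\partial_2h\ge0.$$
By Liouville's theorem, $\partial_2h$ is constant. In two dimensions this makes $h$ affine. An affine function with $|h|\le e^{\omega\cdot x}$ vanishes identically, a contradiction. ∎

## 6. Proof of Theorem 3(b)

Adding dummy variables preserves minimality, so we may take $N=3$. Put $w=u-v$ and $q=\min(u,v)$.

The model for $w$ is the monotone harmonic function $P+x_3$. At scale $r$ the rescaled coupling is of order $r^6$, and the term $x_3$ has relative size $1/r$. To detect that term, we need $w$ to be harmonic up to an error smaller than $\beta^{-1/6}$.

### 6.1. Harmonic approximation

Write $\beta=\varepsilon^{-4}$ and $\ell=\varepsilon|\log\varepsilon|$. Fix $\gamma=0.68$, so that $\frac23<\gamma<\frac9{13}$.

**Lemma 6.1.** *Let $(u,v)$ be a minimizer in $B_2\subset\mathbb R^3$ with $0<u,v\le1$. Let $h$ be harmonic in $B_{3/2}$ with boundary values $w$. For small $\varepsilon$, the following hold.*

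*(a) At any point of $B_{7/4}$ where one component is at least $\ell$, the other component and its gradient are at most $\varepsilon^{10}$. Hence in $B_{7/4}$ we have $q\le\ell$, and $|\Delta w|\le\varepsilon^6$ wherever $|w|\ge\ell$.*

*(b) $\int_{B_{3/2}}|\nabla(w-h)|^2\le C\ell$, and $|w-h|\le C\ell^{1/3}$ in $B_{5/4}$.*

*(c) Suppose $|\nabla h|+|D^2h|\ge\kappa>0$ in $B_{5/4}$ and $\varepsilon\le\varepsilon(\kappa)$. Then*
$$\Big|\int\zeta\,\Delta w\Big|\le C_\kappa\varepsilon^\gamma\|\zeta\|_{C^1}\qquad\text{for }\zeta\in C_c^1(B_1).$$

*Proof.* (a) If $u(x)\ge\ell$, then $u\ge\ell/2$ on $B_{c\ell}(x)$ by (F1). There $\Delta v\ge\frac14\beta\ell^2v$, so comparison gives $v\le Ce^{-c|\log\varepsilon|^2}$ on $B_{c\ell/2}(x)$. The interior gradient estimate bounds $\nabla v(x)$. Finally, $\Delta w=-\beta uvw$.

(b) We first show that
$$\int_{B_{7/4}}|\nabla u||\nabla v|+|\nabla q|^2+\beta u^2v^2\le C\ell. \tag{6.1}$$
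By (a), only the set $\{u<\ell,\ v<\ell\}$ matters. Let $\chi\in C_c^\infty(B_2)$ be a cutoff equal to 1 on $B_{7/4}$. Then $\int\chi\Delta u\le C$. Testing $\Delta u$ against $\chi(\ell-u)^+$ gives $\int_{\{u<\ell\}}\chi|\nabla u|^2\le C\ell$, and likewise for $v$. Also $\beta u^2v^2\le\ell\Delta u$ on $\{u<\ell\}$. This proves (6.1).

Let $\xi$ be a cutoff equal to 0 on $B_{3/2}$ and to 1 outside $B_{7/4}$. Use the competitor $(h^+,h^-)$ inside $B_{3/2}$ and $(w^++\xi q,\ w^-+\xi q)$ outside. Its interaction term is pointwise at most $\beta u^2v^2$. Note that $q\le\ell$ and $|\nabla w||\nabla q|\le|\nabla u||\nabla v|+|\nabla q|^2$. Minimality and (6.1) therefore give
$$\int_{B_{3/2}}|\nabla w|^2\le\int_{B_{3/2}}|\nabla h|^2+C\ell,$$
which is the first claim. Since $w-h$ is uniformly Lipschitz in $B_{4/3}$, Sobolev's inequality gives $\sup_{B_{5/4}}|w-h|^9\le C\int|w-h|^6\le C\ell^3$.

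(c) Set $S(a,b)=\nabla a\otimes\nabla b+\nabla b\otimes\nabla a-(\nabla a\cdot\nabla b)I$, so that
$$\operatorname{div}S(a,b)=\Delta a\,\nabla b+\Delta b\,\nabla a.$$
The stress tensor $S(u,u)+S(v,v)-\beta u^2v^2I$ is divergence free. By (6.1) and (b), it differs from $2S(w,h)-S(h,h)$ by $O(\ell)$ in $L^1(B_{3/2})$. Therefore
$$\Big|\int(X\cdot\nabla h)\,\Delta w\Big|\le C\ell\,\|DX\|_\infty\qquad\text{for }X\in C_c^1(B_1;\mathbb R^3). \tag{6.2}$$

Normalize $\|\zeta\|_{C^1}=1$ and put $\delta=\ell^{2/13}$. Let $\chi=\chi_0(|\nabla h|/\delta)$, where $\chi_0$ is a smooth cutoff equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Apply (6.2) to $X=(1-\chi)\zeta\nabla h/|\nabla h|^2$. This gives
$$\Big|\int(1-\chi)\zeta\,\Delta w\Big|\le C\ell\delta^{-2}=C\ell^{9/13}.$$

It remains to treat $\chi\zeta$. Where $|\nabla h|\le C\delta$, the trace-free matrix $D^2h$ has two eigenvalues of modulus at least $c\kappa$. By the inverse function theorem, the part of this set in $B_{9/8}$ has volume at most $C_\kappa\delta^2$. We can thus write $\chi\zeta=\sum\zeta_j$ with at most $C_\kappa/\delta$ terms, where
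$$\operatorname{supp}\zeta_j\subset B_\delta(x_j),\qquad|\nabla\zeta_j|\le C/\delta,\qquad|\nabla h(x_j)|\le2\delta.$$
Since $\ell^{1/3}\le\delta^2$, part (b) shows that $w$ oscillates by at most $C\delta^2$ on $B_{2\delta}(x_j)$.

If $|w|\ge\ell$ throughout this ball, then $|\int\zeta_j\Delta w|\le C\varepsilon^6\delta^3$ by (a). Otherwise $u,v\le C\delta^2$ there. Rescale with length $\delta$ and amplitude $C\delta^2$. The new value of $\ell$ is at most $\ell\delta^{-3/2}$, which is small. Part (b) gives
$$\Big|\int\zeta_j\Delta w\Big|\le C\delta^3(\ell\delta^{-3/2})^{1/2}.$$
The sum over $j$ is at most $C_\kappa\ell^{1/2}\delta^{5/4}=C_\kappa\ell^{9/13}$. This proves (c). ∎

### 6.2. Monotone minimizers on a bounded domain

We choose a domain whose boundary does not meet the interface. With $z=x_1+ix_2$, let
$$h_0=\log|1+z^2|=P+O(|z|^4),\qquad M=\{z:|h_0|<1\}\times(\mathbb R/2\pi\mathbb Z).$$
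The domain $M$ is smooth, bounded and connected. The only critical points of $h_0$ lie on the axis $z=0$, where $D^2h_0\ne0$.

For large $R$, let $\beta=R^6$ and consider the harmonic function
$$h_R=h_0+R^{-1}\cosh x_1\sin x_3.$$
Let $(u,v)$ be a nonnegative minimizer on $M$ with boundary values $(h_R^+,h_R^-)$. It is smooth up to the boundary, analytic inside, and satisfies $0<u,v\le2$ in $M$. Its energy is at most $\int_M|\nabla h_R|^2$. By (F2) and weak $H^1$ compactness, $(u,v)\to(h_0^+,h_0^-)$ locally uniformly as $R\to\infty$.

We claim that
$$\|w-h_R\|_{L^1(M)}\le C\varepsilon^\gamma. \tag{6.3}$$
By Lemma 6.1(a), $v\le C\varepsilon^{10}$ on $\{h_0=\frac12\}$. By subharmonicity, the same bound holds on $\{h_0\ge\frac12\}$. Likewise $u\le C\varepsilon^{10}$ on $\{h_0\le-\frac12\}$. Thus $|\Delta w|\le C\varepsilon^6$ on both sets.

The rest of $M$ is covered by finitely many balls in which Lemma 6.1(c) applies, since the harmonic replacements converge to $h_0$. A partition of unity gives $|\int_M\zeta\Delta w|\le C\varepsilon^\gamma\|\zeta\|_{C^1(\overline M)}$. Choosing $\zeta$ with $\Delta\zeta=\operatorname{sign}(w-h_R)$ and zero boundary values proves (6.3).

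Next we show that
$$\partial_3u\ge0\ge\partial_3v\qquad\text{for }|x_3|<\pi/2. \tag{6.4}$$
We use polarization. Fix $|t|<\pi/2$, and let a star denote reflection in $x_3=t$. On $M_t=\{t<x_3<t+\pi\}$ we have $h_R>h_R^*$. Replace $(u,v)$ by $(\max(u,u^*),\min(v,v^*))$ on $M_t$, and by $(\min(u,u^*),\max(v,v^*))$ elsewhere.

This preserves the boundary values and the Dirichlet energy, and does not increase $\int u^2v^2$. The new pair is therefore a minimizer, hence analytic. Its first component equals $u$ in $M_t$ near $\{h_0=1\}$, and its second equals $v$ in $M_t$ near $\{h_0=-1\}$. So it equals $(u,v)$ everywhere. Thus $u\ge u^*$ and $v\le v^*$ on $M_t$, which gives (6.4).

### 6.3. Descending to unit scale

Replace $(u,v)$ by $R^2(u,v)(\cdot/R)$, which solves (1.2). Put $H_R=R^2h_R(\cdot/R)$ and $\alpha=2-\frac32\gamma=0.98$. Let $w_r=w*\eta_r$, where $\eta$ is a radial mollifier supported in $B_{1/2}$.

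For $x=(0,0,t)$ with $|t|\le R$, call $(x,r)$ *good* if
$$|u-P^+|+|v-P^-|\le\tau r^2\quad\text{in }B_{2r}(x).$$
Here $\tau\in(0,1)$ is fixed so small that, for a good pair, the harmonic replacement $h$ of $w$ in $B_{3r/2}(x)$ satisfies $|D^2h|\ge1$ in $B_{5r/4}(x)$.

If $(x,r)$ is good and $r$ is large, Lemma 6.1 applies after rescaling, with $\varepsilon\asymp r^{-3/2}$. It gives
$$|w-h|+q\le Cr^{7/4}\ \text{ in }B_r(x),\qquad|w(x)-w_r(x)|\le Cr^{7/4}. \tag{6.5}$$
For fixed $\theta\in(0,\frac12)$, it also gives
$$|D^j(w_r-w_{\theta r})(x)|\le C_\theta r^{\alpha-j}\qquad(j=0,1,2). \tag{6.6}$$
Indeed, by Newton's theorem $\eta-\eta_\theta$ is the Laplacian of a function in $C_c^\infty(B_1)$. Apply Lemma 6.1(c) to that function and its derivatives.

Suppose in addition that
$$|w_r(x)|+r|\nabla w_r(x)|+r^2|D^2w_r(x)-D^2P|\le\tau'r^2. \tag{6.7}$$
The harmonic function $h-P$ is bounded by $\tau r^2$. Its Taylor expansion at $x$, together with (6.5), gives
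$$|u-P^+|+|v-P^-|\le C(\tau\theta^3+\tau'+r^{-1/4})r^2\quad\text{in }B_{2\theta r}(x).$$
Fix $\theta$ small, then $\tau'$ small. For $r\ge r_0$ with $r_0$ large, we conclude that $(x,\theta r)$ is good.

From now on, $R$, $r_0$ and all mollification radii are powers of $1/\theta$. Let $r_1=cR$ with $c$ small and fixed. By Section 6.2, every pair $(x,r_1)$ is good for large $R$. By (6.3) and the harmonicity of $H_R$,
$$|D^j(w_{r_1}-H_R)(x)|\le CR^{\alpha-j}\qquad(j=0,1,2).$$

Let $r(x)\ge r_0$ be the least radius such that $(x,r)$ is good for all $r(x)\le r\le r_1$. Sum (6.6), using $0<\alpha<1$. For those radii we obtain
$$\begin{aligned}
|w_r(x)-R\sin(t/R)|&\le CR^\alpha,\\
|\nabla w_r(x)-\cos(t/R)\,\mathbf e_3|&\le Cr^{\alpha-1},\\
|D^2w_r(x)-D^2P|&\le C/r,
\end{aligned} \tag{6.8}$$
with $C$ independent of $R$ and $r_0$.

Fix $r_0$ so large that the last two terms on the left of (6.7) have sum at most $\tau'r^2/2$. If $r(x)>r_0$, then (6.7) must fail at $r(x)$, so $|w_{r(x)}(x)|\ge\tau'r(x)^2/2$. Combining this with (6.5), we get in all cases
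$$|w(x)-w_{r(x)}(x)|\le\tfrac12|w_{r(x)}(x)|+C',\qquad r(x)^2\le C'(1+|w(x)|), \tag{6.9}$$
with $C'$ independent of $R$.

By (6.8) and (6.9), $w$ is positive at $(0,0,R)$ and negative at $(0,0,-R)$. Choose a zero $x_R=(0,0,t_R)$ between them. The same estimates show that $r(x_R)$ is bounded and that $t_R=o(R)$.

### 6.4. The entire solution

Translate $x_R$ to the origin and let $R\to\infty$. Every sufficiently large fixed radius is good, so the solutions are locally bounded. A subsequence converges in $C^2_{loc}$ to an entire minimizer $(u,v)$ with $u+v\le C(1+|x|^2)$. Goodness shows that neither component vanishes identically, so both are positive. By (6.4) and (6.8),
$$\partial_3u\ge0\ge\partial_3v,\qquad\nabla w_r(0)\to\mathbf e_3,\qquad D^2w_r(0)\to D^2P\quad\text{as }r\to\infty.$$

**Strict monotonicity.** The nonnegative functions $\varphi=\partial_3u$ and $\psi=-\partial_3v$ are not both identically zero, because $\partial_3w_r(0)\to1$. They satisfy
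$$-\Delta\varphi+v^2\varphi=2uv\psi,\qquad-\Delta\psi+u^2\psi=2uv\varphi.$$
By the strong maximum principle, both are positive.

**Blow-down.** By (F2), every subsequential limit of $\rho^{-2}(u,v)(\rho\,\cdot)$ as $\rho\to\infty$ has the form $(h^+,h^-)$, with $h$ harmonic and $|h|\le C|x|^2$. Thus $h$ is a homogeneous quadratic. Since $D^2w_r(0)\to D^2P$, we have $h=P$. In particular, neither component is one-dimensional.

**Limits.** Suppose that $w(t\mathbf e_3)$ is bounded for $t\ge0$. For each fixed $t\ge0$, apply (6.5), (6.8) and (6.9) to the approximating solutions at $x_R+t\mathbf e_3$. In the limit we obtain one large radius $r$, independent of $t$, such that $\partial_3w_r(t\mathbf e_3)\ge\frac12$ and $w_r(t\mathbf e_3)$ is bounded on $t\ge0$. This is impossible.

Hence $u(t\mathbf e_3)\to\infty$. By monotonicity, $v$ is bounded on each half-cylinder $\{|x'|\le\rho,\ x_3\ge0\}$. Harnack's inequality gives $u(x',t)\to\infty$ locally uniformly in $x'$. The equation $\Delta v=u^2v$ then forces $v(x',t)\to0$. The case $t\to-\infty$ is symmetric.

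**Level sets.** If the components had common level sets, then $v=\Gamma(u)$ with $\Gamma$ smooth and $\Gamma'<0$. The equations would give
$$\Gamma''(u)|\nabla u|^2=u^2\Gamma(u)-u\,\Gamma'(u)\Gamma(u)^2>0.$$
So $|\nabla u|$ would be a positive function of $u$. A reparametrization $f$ of $u$ would then be a smooth entire solution of $|\nabla f|=1$, and hence affine. This contradicts the blow-down. ∎
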